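\documentclass[10pt,a4paper,reqno]{amsart}

\usepackage{amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage[colorlinks]{hyperref}

\setlist[enumerate]{label=(\roman*),itemsep=0ex}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\co}{\colon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Zt}{\mathbb{Z}_{(2)}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\HF}{H\mathbb{F}}
\newcommand{\MU}{\mathit{MU}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Sy}{\mathfrak{S}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\St}{\mathrm{St}}
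\newcommand{\Tw}{\mathrm{Tw}}
\newcommand{\at}{\mathrm{at}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bX}{\mathbf{X}}

\begin{document}

\title{Finite Modules over the Mod 2 Steenrod Algebra:\\ Realisability and Smash Factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Steenrod algebra, realisation problem, finite spectra, Steinberg module.}
\subjclass[2020]{55S10, 55P42, 55T15, 20G10}

\begin{abstract}
We solve the realisation problem for finite modules over the mod~2 Steenrod
algebra up to a finite smash factor. For each finite range of degrees there is
a non-zero finite spectrum $M$ such that every finite module in that range
becomes the cohomology of a finite spectrum on tensoring with $H^*M$. The
corresponding statement holds for module maps. It follows that finite spectra
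with isomorphic cohomology become equivalent, and that maps of Adams filtration
at least two become null, after smashing with a non-zero finite spectrum.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The realisation problem asks which modules over the mod~2 Steenrod algebra $\A$
occur as the cohomology of a spectrum. For modules of dimension two it is the
Hopf invariant one problem, solved by Adams~\cite{Adams}. For a general finite
module $N$ there is a sequence of obstructions in the groups
$\Ext_\A^{s+2,s}(N,N)$, $s\geq1$, going back to Toda~\cite{Toda}; see
also~\cite{BKS} for the first of these in a related setting. The obstructions
are rarely computable, and positive results have usually concerned one small
module at a time, as in the realisation of $\A(1)$ by Davis and
Mahowald~\cite{DavisMahowald}.

For many purposes one can afford to enlarge the module. Mitchell~\cite{Mitchell}
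constructed finite spectra whose cohomology is free over any given finite
sub-Hopf algebra of $\A$. J.~Smith obtained similar spectra as summands of smash
powers, see~\cite[Chapter~6 and Appendix~C]{RavenelOrange}, and these are the
basis of the periodicity theorem of Hopkins and Smith~\cite{HopkinsSmith}. Such
constructions control the restriction of the cohomology to a finite subalgebra,
and they realise a high power of a given class in $\Ext$. They leave open
whether an \emph{arbitrary} finite module, or a prescribed map of modules,
becomes realisable after tensoring with the cohomology of some non-zero finite
spectrum.

Our main result answers this question affirmatively, with a factor that depends
only on the range of degrees occupied by the module
(Theorem~\ref{thm:main}).

\begin{thm*}
For every $d\geq 0$ there is a non-zero finite $2$-local spectrum $M$ such that,
for every finite $\A$-module $N$ concentrated in degrees $0,\dots,d$, the module
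$N\otimes H^*M$ is the cohomology of a finite spectrum.
\end{thm*}

The conclusion concerns the whole $\A$-module structure, and we know of no
earlier result of this kind for arbitrary $N$. The theorem does not decide
whether $N$ itself is realisable, and the spectra $M$ that we construct are very
large.

Three ingredients of the proof are due to others. We split smash powers with
idempotents of symmetric groups, as Smith did. We use vanishing lines in the
Adams spectral sequence based on Ravenel's spectra $X(n)$, as in the nilpotence
theorem of Devinatz, Hopkins and Smith~\cite{DHS}. We produce these lines with
Steinberg modules, whose ability to absorb cohomology is familiar from the work
of Haboush~\cite{Haboush} and of Mitchell~\cite{Mitchell}. A vanishing line,
however, says nothing about obstructions of low filtration. The new step removes
those: every cohomology class of degree at least two of a truncated group of
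coordinate changes is killed by tensoring with the homology of a finite spectrum
(Theorem~\ref{thm:negligible}). We express a product of one-dimensional classes
through Atiyah classes~\cite{Atiyah} over an exterior algebra, and then twist
repeatedly to push it into ever higher powers of the augmentation ideal. The
statement is reminiscent of Ocneanu's vanishing of $2$-cohomology for amenable
groups~\cite{Ocneanu}, although we use no result from that theory.

We also obtain a description of the classical Adams spectral sequence of a
finite spectrum up to smash factors. Classes on the lines $s=0,1$ become
permanent cycles, and all other classes become zero
(Corollary~\ref{cor:ASS}). Realisations are unique up to a smash factor
(Corollary~\ref{cor:unique}), and there is an algebraic criterion for a map to
be annihilated by a non-zero finite spectrum (Corollary~\ref{cor:criterion}).

\subsubsection*{Outline of the paper}
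Section~\ref{sec:prelim} collects what we need about $X(n)$ and Steinberg
modules. Section~\ref{sec:twist} proves the algebraic vanishing theorem.
Section~\ref{sec:real} transports it from $X(n)$ to complex bordism and then to
ordinary homology, where it gives the main theorem. Section~\ref{sec:ASS} treats
the consequences for the Adams spectral sequence.

\section{Preliminaries}
\label{sec:prelim}

\subsection*{Finite spectra}

All spectra are $2$-local. We write $\F$ for the field with two elements, $H_*$
for homology with coefficients in $\F$, and $\A_*$ for the dual Steenrod
algebra. Linear duality identifies finite $\A$-modules with finite
$\A_*$-comodules, and we work with the latter. A bounded below spectrum of
finite type is always given a minimal cell structure, so that its cells form a
basis of its homology.

For a finite spectrum $M$ with dual $DM$, let $\End M=DM\wedge M$. Its unit
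gives a map $W\to W\wedge\End M$ for each spectrum $W$, and we write $z\wedge 1$
for the image of a class $z$ under it. A smash product of non-zero finite
spectra is non-zero, and $\End(M\wedge M')\simeq\End M\wedge\End M'$. We may
therefore apply finitely many such maps in succession.

\subsection*{The spectra \texorpdfstring{$X(n)$}{X(n)}}

Fix $n\geq2$ and let $T=X(n)$ be the Thom spectrum of
$\Omega SU(n)\to BU$. The following facts may be found
in~\cite[\S3]{RavenelLoc} and~\cite{DHS}. The spectrum $T$ is a connective,
associative and homotopy commutative ring spectrum with cells in even dimensions
and $\pi_0T=\Zt$. The Hopf map $\eta$ vanishes in $T_*$, and
$\MU=\operatorname{colim}_nX(n)$. There is an orientation of
$\mathbb{CP}^n$, and
\[
 T_*T=T_*\otimes O,\qquad O=\Zt[b_1,\dots,b_{n-1}],\qquad |b_i|=2i,
\]
where $x+b_1x^2+\dots+b_{n-1}x^n$ relates the two orientations over $T\wedge T$.
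Thus the coproduct and conjugation restrict to $O$, and make it the coordinate
ring of the group scheme $G$ of such series under composition modulo $x^{n+1}$.
In other words, the Hopf algebroid $(T_*,T_*T)$ is split in the sense
of~\cite[Appendix~A1]{RavenelGreen}.

By a \emph{$G$-module} we mean a graded $O$-comodule; maps have degree zero. We
write $H^s(G,N)$ for the cohomology of the cobar complex of $N$ in internal
degree zero. If $2N=0$, it is the degree zero part of the cohomology of the
group scheme $G_\F$, and we shall describe cocycles by their values on points
$g$ of $G$ over commutative $\F$-algebras.

For each spectrum $W$, the group $T_*W$ is a $G$-module, external products are
equivariant, and the $T$-based Adams spectral sequence has
\[
 E_2^{s,t}(W)=H^s(G,\Sigma^{-t}T_*W).
\]

\begin{defn}
A \emph{lattice} is a $G$-module that is finitely generated and free over $\Zt$
and is concentrated in even degrees. A finite spectrum $M$ \emph{represents} a
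lattice $U$ if there is given a $G$-map $U\to T_*M$ inducing an isomorphism
$T_*\otimes U\cong T_*M$. A lattice is \emph{geometric} if it is so
represented. A $G$-module over $\F$ is \emph{geometric} if it is the reduction
of a geometric lattice.
\end{defn}

If $M$ represents $U$, then $T\wedge M$ is a free $T$-module. Hence
$T_*(W\wedge M)\cong T_*W\otimes U$ for every $W$, and $DM$ represents $U^\vee$.
Geometric lattices are therefore closed under finite sums, tensor products and
duals. If $e\in\Zt[\Sy_m]$ is an idempotent, the summand $eM^{\wedge m}$
represents $eU^{\otimes m}$.

The $2j$-skeleton of $T$ represents the submodule $O_{\leq2j}$ of the regular
comodule. Indeed, the Atiyah--Hirzebruch spectral sequence for $T_*T$ collapses,
so the $T$-homology of the skeleton is the free $T_*$-submodule on the monomials
of degree at most $2j$. Put $L=(O_{\leq 2j})^\vee$. Dualising the unit gives an
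exact sequence
\begin{equation}\label{eq:standard}
 0\to V\to L\xrightarrow{\ \varepsilon\ }\Zt\to0,
\end{equation}
represented by a fibre sequence $\bV\to\bL\to\Sph$ of finite spectra. We call
\eqref{eq:standard} and its reduction modulo~$2$ a \emph{standard extension},
and we call the class $f\in H^1(G,V)$ of the reduction a \emph{standard class}.
The same letters will denote these lattices and their reductions.

\begin{lem}\label{lem:universal}
Let $N$ be a $G$-module over $\F$ and let $c\in H^s(G,N)$, with $s\geq1$. There
are a standard class $f$ and a $G$-map $V^{\otimes s}\to N$ that takes
$f^{\otimes s}$ to $c$.
\end{lem}
\begin{proof}
Let $Q$ be the cokernel of the unit $\F\to O/2$. For every $N'$ over $\F$, the
comodule $N'\otimes O$ is cofree. The iterated connecting map
$H^0(G,N\otimes Q^{\otimes s})\to H^s(G,N)$ is therefore surjective. A preimage
of $c$ lies in $N\otimes(Q_{\leq2j})^{\otimes s}$ for some $j$, and so is a
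$G$-map $V^{\otimes s}\to N$. On such maps the connecting map is evaluation on
$f^{\otimes s}$.
\end{proof}

The same proof applies to $\A_*$-comodules, with the skeleta of $\HF$ in place
of those of $T$.

\subsection*{Steinberg modules}

Let $U$ be an $\F$-vector space of dimension $d+1$, let
$\lambda=(d,d-1,\dots,1,0)$ and $m_d=d(d+1)/2$, and let $q=2^r$. The Steinberg
module $\St_q(U)$ is the simple $\GL(U)$-module of highest weight
$(q-1)\lambda$. It coincides with the Weyl module and the induced module of that
weight, it has dimension $q^{m_d}$, and it is projective and injective over the
$r$-th Frobenius kernel of $\SL(U)$; see~\cite[II.3.18--19 and
II.10.2]{Jantzen}. It remains projective and injective over every closed
subgroup scheme of that kernel.

All hook lengths of $\lambda$ are odd. Its normalised Young symmetriser is thus
an idempotent $e_d\in\Zt[\Sy_{m_d}]$. The module $e_dU^{\otimes m_d}$ has
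character
\begin{equation}\label{eq:character}
 s_\lambda(t_0,\dots,t_d)=\prod_{i<j}(t_i+t_j),
\end{equation}
so its highest weight and dimension show that it is $\St_2(U)$. We abbreviate it
to $\St(U)$.

\begin{lem}\label{lem:idempotent}
For $m=(q-1)m_d$, there is an idempotent $e\in\Zt[\Sy_m]$ with
$eU^{\otimes m}\cong\St_q(U)$.
\end{lem}
\begin{proof}
The summand $\St(U)^{\otimes(q-1)}$ of $U^{\otimes m}$ has highest weight
$(q-1)\lambda$, with multiplicity one. It therefore receives a map from the Weyl
module of that weight and maps to the induced module, with non-zero composite.
So $\St_q(U)$ is a summand of $U^{\otimes m}$. The map
$\F[\Sy_m]\to\End_{\GL(U)}(U^{\otimes m})$ is
surjective~\cite{DeConciniProcesi}, and hence the projection lifts to an
idempotent of $\F[\Sy_m]$, and then of $\mathbb Z_2[\Sy_m]$. Since
$\mathbb Q[\Sy_m]$ is a product of matrix algebras over $\mathbb Q$, its
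idempotents are dense among those of $\mathbb Q_2[\Sy_m]$. A sufficiently close
rational idempotent has coefficients in $\Zt$ and the same reduction.
\end{proof}

\begin{lem}\label{lem:vanishing}
There is an integer $C\geq1$, depending only on $n$, with the following
property. For every $q=2^r$, $r\geq1$, there is a non-zero geometric lattice
$S_q$ such that
\[
 H^s(G,N\otimes\End S_q)=0\qquad\text{for }2qs>w+Cq,
\]
whenever $N$ is a $G$-module concentrated in degrees $\geq-w$.
\end{lem}
\begin{proof}
Let $U=O_{\leq2(n-1)}$, of rank $d+1$, say. Its matrix coefficients generate
$O$, so it embeds the unipotent group $G_\F$ as a closed subgroup of $\SL(U/2)$.
Put $S_q=eU^{\otimes m}$, with $e$ and $m$ as in Lemma~\ref{lem:idempotent}, and
put $C=2(n-1)m_d$. Then $\End S_q$ lies in degrees $\geq-Cq$.

Suppose first that $N=\Sigma^j\F$, with $j\geq-w$. The module
$K=N\otimes\End S_q$ is injective over the Frobenius kernel $G_r$ of $G_\F$.
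The Hochschild--Serre spectral sequence gives
$H^s(G,K)=H^s(G_\F/G_r,K^{G_r})$. The coordinate ring
$\F[b_1^q,\dots,b_{n-1}^q]$ of the quotient has augmentation ideal in degrees
$\geq2q$. Its normalised cobar complex thus vanishes in internal degree zero
when $2qs>w+Cq$.

Now consider the normalised cobar complex of $\Sigma^j\End S_q$ in internal
degree zero. It is a bounded complex of finitely generated free $\Zt$-modules
whose reduction has no cohomology in the stated range. It is therefore homotopy
equivalent to a complex that vanishes in that range. This proves the lemma for
every $N$ concentrated in a single degree. The general case follows on filtering
$N$ by the submodules $N_{\leq j}$.
\end{proof}

\section{Twisted modules and negligibility}
\label{sec:twist}

In this section, modules and undecorated tensor products are over $\F$, except
where lattices are mentioned.

\subsection*{Atiyah classes}

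For a finite-dimensional $G$-module $V$, let $\Lambda=\Lambda(V)$ be the
exterior algebra and $\m$ its augmentation ideal. This algebra is commutative,
and for every commutative $\F$-algebra $R$, each element of $\m\otimes R$ has
square zero. Contraction with $\xi\in V^\vee$ is a derivation $\partial_\xi$ of
$\Lambda$, which maps $\m^\ell$ to $\m^{\ell-1}$.

A \emph{bundle} is a finite free graded $\Lambda$-module $K$ with a compatible
action of $G$. A \emph{connection} on $K$ is an element
$\nabla\in V\otimes\End_\F K$ of degree zero such that
$[\nabla_\xi,v]=\xi(v)$ for all $\xi\in V^\vee$ and $v\in V$. Connections exist,
and any two differ by an element of $V\otimes\End_\Lambda K$. The cocycle
$g\mapsto g\nabla-\nabla$ therefore defines the \emph{Atiyah class}
\[
 \at(K)\in H^1(G,V\otimes\End_\Lambda K).
\]
By construction, it maps to zero in $H^1(G,V\otimes\End_\F K)$. Tensor products
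of connections show that
$\at(K\otimes_\Lambda K')=\at(K)\otimes1+1\otimes\at(K')$. For a
finite-dimensional $G$-module $U$, we have $\at(U\otimes\Lambda)=0$.

\begin{defn}
A class in $H^s(G,N\otimes\End_\Lambda K)$ has \emph{order at least $\ell$} if
it lies in the image of $H^s(G,N\otimes\m^\ell\End_\Lambda K)$.
\end{defn}

Orders add under cup products, and they are preserved on passing from $K$ to
$K\otimes_\Lambda K'$.

Let $L=\F\oplus V$, with $\dim V=d$. For $v\in V$, let $y_v$ be the
endomorphism of $L$ that sends $1$ to $v$ and kills $V$. It acts as a derivation
on the tensor powers of $L$, and so acts on $\St(L)$. These operators commute
and have square zero, so $\St(L)$ is a $\Lambda$-module. We write $u_v$ for the
action of the translation $1+y_v\in\GL(L)$ on $\St(L)$.

\begin{lem}\label{lem:weyl}
The $\Lambda$-module $\St(L)$ is free and has a $\GL(V)$-invariant connection
$\nabla$. For every commutative $\F$-algebra $R$ and every $v\in V\otimes R$,
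\[
 u_v\nabla_\xi u_v^{-1}-\nabla_\xi\equiv\xi(v)
 \pmod{\m\End_\Lambda\St(L)\otimes R}.
\]
If the coordinates of $v$ have square zero, the congruence is an equality.
\end{lem}
\begin{proof}
The translations form a vector subgroup of $\SL(L)$, and the group algebra of
its first Frobenius kernel is $\Lambda$. So $\St(L)$ is projective over the
local ring $\Lambda$, and hence free.

Give $\St(L)$ a weight grading by counting tensor factors from $V$. By
\eqref{eq:character}, the weights occupy an interval of length $d$, as do those
of $\Lambda$. A homogeneous basis must therefore lie in the lowest weight space
$K_0$. Multiplication is then a $\GL(V)$-equivariant isomorphism
$\Lambda\otimes K_0\cong\St(L)$, and we put
$\nabla_\xi=\partial_\xi\otimes1$.

We have $u_v=1+y_v$ modulo operators of weight at least two. The left side of
the congruence is thus $[y_v,\nabla_\xi]=\xi(v)$ modulo $\Lambda$-linear
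operators of positive weight, and those lie in $\m\otimes\End K_0\otimes R$.
Finally, if $v=\sum_ir_iv_i$ with $v_i\in V$ and $r_i^2=0$, then
$u_v=\prod_i(1+r_iy_{v_i})$. Conjugation by the $i$-th factor adds exactly
$r_i\xi(v_i)$ to $\nabla_\xi$.
\end{proof}

Now let $L$ be a standard extension, split as a graded vector space. A point $g$
of $G$ acts on $L$ by an element of $\GL(V)$ followed by translation by a vector
$v(g)$, and the cocycle $g\mapsto v(g)$ represents $f$. Hence $\St(L)$ is a
bundle, and Lemma~\ref{lem:weyl} gives
\begin{equation}\label{eq:atiyah}
 \at(\St(L))=f\cdot\id+\alpha,\qquad\text{with $\alpha$ of order at least $1$.}
\end{equation}

\subsection*{Twists}

Fix two standard extensions $0\to V_i\to L_i\to\F\to0$, for $i=1,2$. From now
on, let
\[
 V=V_1\oplus V_2,\qquad \Lambda=\Lambda(V),\qquad
 B=\St(L_1)\otimes\St(L_2).
\]
Thus $B$ is a bundle over $\Lambda$.

Consider a further standard extension $0\to V'\to L'\to\F\to0$, with class $f'$,
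and an integer $\ell\geq1$. Put $P=V'\otimes(V^{\otimes\ell})^\vee$. The
multiplication $V^{\otimes\ell}\to\m^\ell$ gives a $G$-map
$V'\to P\otimes\m^\ell$. Let $p\in H^1(G,P\otimes\Lambda)$ be the image of $f'$,
and let $X$ be the pushout of bundles
\[
 L'\otimes\Lambda\longleftarrow V'\otimes\Lambda\longrightarrow
 P\otimes\Lambda .
\]
With $d=\dim P$, we define the \emph{twist}
\[
 \Tw(L',\ell)=e_d\,X^{\otimes_\Lambda m_d}.
\]

\begin{lem}\label{lem:twist}
Let $K=\Tw(L',\ell)$.
\begin{enumerate}
\item The class $p$ maps to zero in $H^1(G,P\otimes\End_\Lambda K)$.
\item The class $\at(K)$ has order at least $\ell-1$.
\end{enumerate}
\end{lem}
\begin{proof}
As $\Lambda$-modules, $X=(\F\oplus P)\otimes\Lambda$ and
$K=\St(\F\oplus P)\otimes\Lambda$. A point $g\in G(R)$ acts on $K$ by the
diagonal action followed by $u_{p(g)}$, where
$g\mapsto p(g)\in P\otimes\m^\ell\otimes R$ is a cocycle representing $p$.

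The coordinates of $p(g)$ have square zero. Apply Lemma~\ref{lem:weyl} to the
vector space $P$ and the ring $\Lambda\otimes R$. It provides a
$\GL(P)$-invariant element
$\nabla\in P\otimes\End_\F\St(\F\oplus P)\subset P\otimes\End_\Lambda K$ with
$g\nabla-\nabla=p(g)$. This proves~(i).

For (ii), use the connection $1\otimes\partial$ on $K$. It is invariant under
the diagonal action. The matrix $u_{p(g)}$ is congruent to $1$ modulo
$\m^\ell$, so its derivatives have entries in $\m^{\ell-1}\otimes R$.
\end{proof}

The next result is what makes these constructions available in topology.

\begin{prop}\label{prop:geometric}
If $K_1,\dots,K_h$ are twists, then
$B\otimes_\Lambda K_1\otimes_\Lambda\dots\otimes_\Lambda K_h$ is a non-zero
geometric $G$-module.
\end{prop}
\begin{proof}
The module is a tensor product of non-zero free $\Lambda$-modules, so it is
non-zero. We construct a representing spectrum in three steps.

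\emph{Step 1: a commutative algebra.} Let $Z_i=\Sph\oplus\bV_i$ be the trivial
square-zero $\mathbb E_\infty$-ring~\cite[\S7.3.4]{LurieHA}. Regard $\Sph$ and
$\bV_i$ as $Z_i$-modules through the augmentation. Let
$\delta,\phi\co\Sph\to\Sigma\bV_i$ be the boundary maps of
$\bV_i\to Z_i\to\Sph$ and $\bV_i\to\bL_i\to\Sph$ respectively, where the second
is made a $Z_i$-module map through the augmentation. As a map of spectra
$\delta$ is null, so the fibre of $\delta+\phi$ is a $Z_i$-module with
underlying spectrum $\bL_i$. On the other hand, $T\wedge\phi$ is null as a map
of $T$-modules, and hence as a map of $T\wedge Z_i$-modules. So $T_*\bL_i$ is
isomorphic to $T_*Z_i$ as an extension of $T_*Z_i$-modules. The action of
$v\in V_i$ on $l\in L_i$ is consequently $v\cdot l=\varepsilon(l)v$.

Let $d_i=\dim V_i$, $k_i=m_{d_i}$ and $\Pi=\Sy_{k_1}\times\Sy_{k_2}$. In the
$\infty$-category of spectra with $\Pi$-action, we have the commutative algebra
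and module
\[
 A=Z_1^{\wedge k_1}\wedge Z_2^{\wedge k_2},\qquad
 Y_0=\bL_1^{\wedge k_1}\wedge\bL_2^{\wedge k_2}.
\]
Let $A^\circ$ and $Y_0^\circ$ be the tensor product lattices that they
represent. The summand of $Z_i^{\wedge k_i}$ that is linear in $\bV_i$ is
coinduced from $\Sy_{k_i-1}$. There is thus an equivariant diagonal map
$\bV_i\to A$, where $\Pi$ acts trivially on the source. On lattices, it sends
$v$ to the sum of the copies of $v$ in the $k_i$ tensor factors. Modulo~$2$,
these maps induce a homomorphism $\Lambda\to(A^\circ/2)^\Pi$, through which $v$
acts on $Y_0^\circ/2$ as $y_v$.

\emph{Step 2: the pushouts.} Given a twist $\Tw(L',\ell)$, put
$\bP=\bV'\wedge D\big((\bV_1\vee\bV_2)^{\wedge\ell}\big)$. The diagonal maps and
the multiplication of $A$ give an equivariant map $\bV'\to\bP\wedge A$. Let
$\bX$ be the pushout of $\Pi$-equivariant $A$-modules
\[
 \bL'\wedge A\longleftarrow\bV'\wedge A\longrightarrow\bP\wedge A .
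\]
For an $A$-module $Y$, the spectrum $Y\wedge_A\bX$ is the same pushout with $Y$
in place of $A$, and its left-hand map is injective on $T$-homology. Hence $T_*$
preserves this pushout. Taking $Y=A$, we find that $\bX$ represents a lattice
$X^\circ$ with $X^\circ/2=X\otimes_\Lambda A^\circ/2$, where $\Pi$ acts only on
the second factor. More generally, suppose that $Y$ is finite and represents an
$A^\circ$-stable lattice $Y^\circ$. Then $Y\wedge_A\bX$ is finite and represents
$Y^\circ\otimes_{A^\circ}X^\circ$, by way of the external product.

\emph{Step 3: the summand.} Write $K_j=e^{(j)}X_j^{\otimes_\Lambda n_j}$. By
Step~2, the finite spectrum
\[
 Y_0\wedge_A\bX_1^{\wedge_An_1}\wedge_A\dots\wedge_A\bX_h^{\wedge_An_h}
\]
represents a lattice with reduction
\[
 \big(L_1^{\otimes k_1}\otimes L_2^{\otimes k_2}\big)
 \otimes_\Lambda X_1^{\otimes_\Lambda n_1}\otimes_\Lambda\dots
 \otimes_\Lambda X_h^{\otimes_\Lambda n_h}.
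\]
The group $\Pi\times\Sy_{n_1}\times\dots\times\Sy_{n_h}$ acts on the spectrum
and preserves the lattice. On the reduction, each symmetric group permutes the
factors of the corresponding tensor power. The summand of the spectrum cut out
by $e_{d_1}\otimes e_{d_2}\otimes e^{(1)}\otimes\dots\otimes e^{(h)}$ therefore
represents a lattice with the required reduction.
\end{proof}

\subsection*{Negligible classes}

\begin{defn}
A class $c\in H^s(G,N)$ is \emph{negligible} if it maps to zero in
$H^s(G,N\otimes\End_\F U)$ for some non-zero geometric $G$-module $U$.
\end{defn}

\begin{thm}\label{thm:negligible}
For every $G$-module $N$ over $\F$ and every $s\geq2$, all classes in $H^s(G,N)$
are negligible.
\end{thm}
\begin{proof}
Each class comes from a finite-dimensional submodule of $N$. For $s\geq C+1$,
the theorem therefore follows from Lemma~\ref{lem:vanishing}, on taking $q$
large. We proceed by descending induction on $s$. Let $s\geq2$, and suppose that
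all classes of degree $s+1$ are negligible. By Lemma~\ref{lem:universal}, it is
enough to show that $f_1^{\otimes s}$ is negligible, where
$f_1\in H^1(G,V_1)$ is a standard class.

\emph{Step 1: a representative of order two.} Write
$\at(\St(L_1))=f_1\cdot\id+\alpha_1$, as in \eqref{eq:atiyah}, and let $\m_1$ be
the augmentation ideal of $\Lambda(V_1)$. By Lemma~\ref{lem:universal}, the
class $\alpha_1$ is the image of a standard class $f_2\in H^1(G,V_2)$ under a
$G$-map
\[
 a\co V_2\longrightarrow V_1\otimes\m_1\End_{\Lambda(V_1)}\St(L_1).
\]
Use these two standard extensions to form $V$, $\Lambda$ and $B$. Call a bundle
\emph{admissible} if it has the form
\[
 K=(B\otimes_\Lambda K_1\otimes_\Lambda\dots\otimes_\Lambda K_h)\otimes U,
\]
where the $K_j$ are twists and $U$ is a non-zero geometric $G$-module. By
Proposition~\ref{prop:geometric}, admissible bundles are non-zero and geometric.

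For such a bundle, let $\at_i(K)\in H^1(G,V_i\otimes\End_\Lambda K)$ be the two
components of $\at(K)$. The map $a$, followed by composition of endomorphisms,
gives a $G$-map $V_2\otimes\End_\F K\to V_1\otimes\End_\F K$. We denote this by
$a$ as well. It preserves $\Lambda$-linear endomorphisms and raises their order
by one. Define
\[
 \gamma(K)=f_1\cdot\id+\at_1(K)+a\big(\at_2(K)\big)
 \ \in\ H^1(G,V_1\otimes\End_\Lambda K).
\]
The Atiyah classes vanish on passing to $\End_\F K$, so the image of $\gamma(K)$
there is $f_1\cdot\id$. It thus suffices to find an admissible $K$ such that
\[
 \gamma(K)^s=0\quad\text{in }H^s(G,V_1^{\otimes s}\otimes\End_\Lambda K).
\]

We show, by induction on $\ell\geq4$, that there is an admissible $K$ for which
\begin{equation}\label{eq:induction}
 \text{$\gamma(K)$ has order at least $2$, and $\gamma(K)^s$ has order at least
 $\ell$.}
\end{equation}
As $\m$ is nilpotent, this will finish the proof. Writing
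$\at(\St(L_2))=f_2\cdot\id+\alpha_2$, and recalling that the characteristic is
two, we find
\[
 \gamma(B)=f_1\cdot\id+(f_1\cdot\id+\alpha_1)+\big(\alpha_1+a(\alpha_2)\big)
 =a(\alpha_2).
\]
This has order at least $2$, so $B$ satisfies \eqref{eq:induction} for $\ell=4$.

\emph{Step 2: a factorisation.} Suppose that $K$ satisfies
\eqref{eq:induction}, and put $F=V_1^{\otimes s}\otimes\End_\Lambda K$. Choose a
preimage of $\gamma(K)^s$ in $H^s(G,\m^\ell F)$. The obstruction to lifting it
along the surjection $V^{\otimes\ell}\otimes F\to\m^\ell F$ is a class of degree
$s+1$. By hypothesis, some non-zero geometric $U$ kills this obstruction.
Replacing $K$ by $K\otimes U$ replaces $F$ by $F\otimes\End_\F U$, and
$\gamma(K)$ by its image. We may therefore assume that $\gamma(K)^s$ is the
image of a class
\[
 c\in H^s(G,V^{\otimes\ell}\otimes F).
\]
By Lemma~\ref{lem:universal}, $c$ is the image of $f'^{\otimes s}$, for a
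standard class $f'$, under a map $V'^{\otimes s}\to V^{\otimes\ell}\otimes F$.
Let $P$ and $p$ be as in the definition of $\Tw(L',\ell)$. The adjoint map
$V'^{\otimes(s-1)}\to P^\vee\otimes F$ takes $f'^{\otimes(s-1)}$ to a class
$c'\in H^{s-1}(G,P^\vee\otimes F)$, and
\begin{equation}\label{eq:factor}
 \gamma(K)^s=p\smile c'
\end{equation}
with respect to the pairing $(P\otimes\Lambda)\otimes(P^\vee\otimes F)\to F$.

\emph{Step 3: twisting.} Put $K'=K\otimes_\Lambda\Tw(L',\ell)$, and let $\gamma$
be the image of $\gamma(K)$ in $H^1(G,V_1\otimes\End_\Lambda K')$. The pairing
in \eqref{eq:factor} extends to
\[
 \big(P\otimes\End_\Lambda\Tw(L',\ell)\big)\otimes(P^\vee\otimes F)
 \longrightarrow V_1^{\otimes s}\otimes\End_\Lambda K'.
\]
So $\gamma^s=0$, by Lemma~\ref{lem:twist}(i). By Lemma~\ref{lem:twist}(ii) and
the additivity of Atiyah classes, $\gamma(K')=\gamma+\beta$, where $\beta$ has
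order at least $\ell-1\geq2$. In particular, $\gamma(K')$ has order at least
$2$. Each term of $(\gamma+\beta)^s$ other than $\gamma^s$ has a factor $\beta$
and $s-1$ further factors of order at least $2$. Its order is thus at least
\[
 (\ell-1)+2(s-1)\geq\ell+1 .
\]
Hence $K'$ satisfies \eqref{eq:induction} for $\ell+1$.
\end{proof}

\section{Primitive classes and realisability}
\label{sec:real}

Let $R$ be a ring spectrum. A class $\rho\in R_0W$ is \emph{primitive} if its
two images in $\pi_0(R\wedge R\wedge W)$ agree. For finite spectra $X$ and $Y$,
the primitive classes in $H_0(DX\wedge Y)$ are the comodule maps
$H_*X\to H_*Y$.

\begin{defn}
A ring spectrum $R$ has the \emph{lifting property} if, for every finite
spectrum $W$ and every primitive $\rho\in R_0W$, there is a non-zero finite
spectrum $M$ such that $\rho\wedge1$ lies in the image of the Hurewicz map
$\pi_0(W\wedge\End M)\to R_0(W\wedge\End M)$.
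\end{defn}

We establish this property first for complex bordism and then for ordinary
homology.

\subsection*{Complex bordism}

\begin{prop}\label{prop:MU}
The spectra $X(n)$, for $n\geq2$, and $\MU$ have the lifting property.
\end{prop}
\begin{proof}
A primitive class in $\MU_0W$ comes from a primitive class in $X(n)_0W$ for some
$n$, so it is enough to treat $T=X(n)$.

We first claim that, for $s\geq2$, every $z\in E_2^{s,t}(W)$ maps to zero in
$E_2^{s,t}(W\wedge\End M)$ for some non-zero finite $M$. Twice the identity of
the Moore spectrum $\Sph/2$ factors through $\eta$, which vanishes in $T_*$. For
every $W'$, the map $T_*W'\to T_*(W'\wedge\End(\Sph/2))$ therefore factors
through $T_*W'/2$. By Theorem~\ref{thm:negligible}, the image of $z$ in
$H^s(G,\Sigma^{-t}T_*W/2)$ is killed by the reduction of a non-zero lattice
represented by some $M'$. Then $M=M'\wedge\Sph/2$ proves the claim.

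Let $\rho\in E_2^{0,0}(W)$, and suppose that it survives to $E_r$, with
$r\geq2$. Apply the claim to a representative of $d_r\rho$ in $E_2^{r,r-1}(W)$.
By naturality, $\rho\wedge1$ survives to $E_{r+1}$. After finitely many such
replacements of $W$, we may assume that $\rho$ survives to $E_{C+1}$, with $C$
as in Lemma~\ref{lem:vanishing}.

Suppose that $W$ now has cells in dimensions $\geq-w$. Choose $q\geq w$, and let
$M$ represent $S_q$. The module $\Sigma^{1-s}T_*W$ lies in degrees
$\geq-(w+s-1)$, and $2qs>w+s-1+Cq$ for $s\geq C+1$. Hence
\[
 E_2^{s,s-1}(W\wedge\End M)=0\qquad(s\geq C+1),
\]
and $\rho\wedge1$ is a permanent cycle. Let $J$ be the fibre of $\Sph\to T$. The
boundary of $\rho\wedge1$ in $\pi_{-1}(J\wedge W\wedge\End M)$ then lifts to
$\pi_{-1}(J^{\wedge s}\wedge W\wedge\End M)$ for every $s$. The latter group
vanishes for large $s$, because $J$ has cells in positive dimensions. So
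$\rho\wedge1$ is in the Hurewicz image.
\end{proof}

\subsection*{Ordinary homology}

Let $v_i\in\MU_{2(2^i-1)}$ be the coefficient of $x^{2^i}$ in the $2$-series,
and let $I_k=(v_0,\dots,v_{k-1})$. The $v_i$ form a regular sequence, $v_k$ is
primitive modulo $I_k$, and the kernel of the Hurewicz map $\MU_*\to H_*\MU$ is
$\bigcup_kI_k$; see~\cite{Landweber} and~\cite[Chapters~3--4]{RavenelGreen}. We
use the category of $\MU$-modules of~\cite{EKMM}.

\begin{lem}\label{lem:compare}
For every skeleton $E$ of $\HF$, there is a non-zero finite spectrum $M$ such
that the unit $\Sph\to\MU\wedge\End M$ extends over $E$.
\end{lem}
\begin{proof}
Put $Q_k=\MU/v_0\wedge_{\MU}\dots\wedge_{\MU}\MU/v_{k-1}$, with $Q_0=\MU$. The
module map $v_i\co\Sigma^{|v_i|}\MU/v_i\to\MU/v_i$ vanishes on the bottom cell.
It is therefore determined by an element of odd degree in $\pi_*(\MU/v_i)$, and
so it is null. It follows that $I_k$ acts trivially on $Q_k$, and that the map
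$Q_k\to Q_k\wedge_{\MU}Q_k$ induced by the unit of the first factor has a
retraction.

We construct non-zero finite spectra $M_k$ and $N_k$ with
\[
 \MU\wedge M_k\simeq Q_k\wedge N_k
\]
as $\MU$-modules, starting from $M_0=N_0=\Sph$. Given $M_k$, the ideal $I_k$
annihilates the unit of $\MU_*\End M_k$, so $v_k\cdot1$ is primitive. By
Proposition~\ref{prop:MU}, there are a non-zero finite $M'$ and a self-map $v$
of $M_k\wedge M'$ such that $\MU\wedge v$ is multiplication by $v_k$. Take
$M_{k+1}$ to be the cofibre of $v$, and $N_{k+1}=N_k\wedge M'$. Since
$H_*Q_{k+1}\neq0$, the spectrum $M_{k+1}$ is non-zero.

Let $\phi\co I\to\Sph$ be the fibre of $\Sph\to E$. It is zero in homology.
Choose $b$ and $k$ with $\dim I\leq b<|v_k|$. Each $v_i$ vanishes in $H_*\MU$,
so $H_*\MU\to H_*Q_k$ is injective. The Hurewicz map
$\pi_jQ_k=(\MU_*/I_k)_j\to H_jQ_k$ is thus injective for $j\leq b$. Hence
$\tau_{\leq b}Q_k$ is a wedge of suspensions of $\HF$. The composite
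$I\to\Sph\to\tau_{\leq b}Q_k$ is therefore null, and for dimensional reasons so
is $I\to\Sph\to Q_k$. Using the retraction above, we see that $\phi\wedge Q_k$
is null as a map of $\MU$-modules. The same then holds for
$\phi\wedge\MU\wedge M_k$. By adjunction, $I\to\MU\wedge\End M_k$ is null.
\end{proof}

\begin{prop}\label{prop:H}
The spectrum $\HF$ has the lifting property.
\end{prop}
\begin{proof}
Let $\rho\in H_0W$ be primitive. For a sufficiently large skeleton $E$ of $\HF$,
it lifts to $\hat\rho\in\pi_0(E\wedge W)$ with
\begin{equation}\label{eq:primitive}
 j_1\hat\rho=j_2\hat\rho\quad\text{in }\pi_0(E\wedge E\wedge W),
\end{equation}
where $j_1,j_2\co E\to E\wedge E$ are the inclusions of the two factors. Let
$R=\End M$ and $u\co E\to\MU\wedge R$ be given by Lemma~\ref{lem:compare}. Let
$\rho_1,\rho_2\in\MU_0(R\wedge R\wedge W)$ be the images of $u\hat\rho$ under
the two inclusions $R\to R\wedge R$.

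Applying $u\wedge u$ to \eqref{eq:primitive} gives
$j_1\rho_1=j_2\rho_2$ in $\pi_0(\MU\wedge\MU\wedge R\wedge R\wedge W)$.
Multiplying the two copies of $\MU$, we get $\rho_1=\rho_2$. So $\rho_1$ is
primitive. By Proposition~\ref{prop:MU}, there is a non-zero finite $M'$ such
that $\rho_1\wedge1$ is the Hurewicz image of a class
$\sigma\in\pi_0(R\wedge R\wedge W\wedge\End M')$.

Let $u'\co E\to\HF\wedge R$ be the composite of $u$ with the Thom map. Apply to
\eqref{eq:primitive} the map $E\wedge E\to\HF\wedge R$ given by $u'$ on the
first factor, the inclusion on the second, and the multiplication of $\HF$. This
gives $u'\hat\rho=1\wedge\rho$. The Hurewicz image of $\sigma$ in ordinary
homology is therefore $\rho\wedge1$, for the spectrum $M\wedge M\wedge M'$.
\end{proof}

\subsection*{Realisability of maps and modules}

We can now prove the main theorem, in its homological form.

\begin{thm}\label{thm:main}
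For every $d\geq0$ there is a non-zero finite spectrum $M$ with the following
properties. Let $X$ and $Y$ be finite spectra with homology in degrees
$0,\dots,d$, and let $N$ be a finite $\A_*$-comodule concentrated in those
degrees.
\begin{enumerate}
\item For every comodule map $\varphi\co H_*X\to H_*Y$, there is a map
 $X\wedge M\to Y\wedge M$ inducing $\varphi\otimes\id$.
\item If $g\co X\to Y$ has Adams filtration at least two, then $g\wedge M$ is
 null.
\item The comodule $N\otimes H_*M$ is the homology of a finite spectrum.
\end{enumerate}
\end{thm}

Each of the three properties passes from $M$ to $M\wedge M'$. The theorem
therefore follows from the next two propositions, the first of which is applied
to $W=DX\wedge Y$.

\begin{prop}\label{prop:maps}
For every $d\geq0$ there is a non-zero finite spectrum $M$ such that, for every
finite $W$ with cells in dimensions $\geq-d$:
\begin{enumerate}
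\item if $\rho\in H_0W$ is primitive, then $\rho\wedge1$ is the Hurewicz image
 of a class in $\pi_0(W\wedge\End M)$;
\item if $g\in\pi_0W$ has Adams filtration at least two, then $g\wedge1=0$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $E$ be the $(d+2)$-skeleton of $\HF$. Let $Z=E\times_{E\wedge E}E$ be the
homotopy pullback of $j_1$ and $j_2$, with unit $\Sph\to Z$ and first projection
$\pi\co Z\to E$. If $x\otimes1=1\otimes y$ in $H_*E\otimes H_*E$, then $x$ is a
scalar. So $\pi_*$ is a comodule map
\[
 \epsilon\co H_*Z\longrightarrow\F\subset H_*E,
\]
which splits the unit. By Proposition~\ref{prop:H}, there are a non-zero finite
$M$ and a map
\begin{equation}\label{eq:retraction}
 r\co Z\longrightarrow\End M\qquad\text{with}\qquad r_*(z)=\epsilon(z)\cdot1 .
\end{equation}

The maps $E\wedge W\to\HF\wedge W$ and
$E\wedge E\wedge W\to\HF\wedge\HF\wedge W$ are isomorphisms on $\pi_0$ and
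$\pi_1$. Hence
\[
 \pi_0(Z\wedge W)\cong\pi_0(Z_\infty\wedge W),\qquad
 Z_\infty=\HF\times_{\HF\wedge\HF}\HF .
\]
A primitive class $\rho$ lifts to $\pi_0(Z_\infty\wedge W)$, and so to
$\pi_0(Z\wedge W)$. By \eqref{eq:retraction}, the image of this lift under
$r\wedge W$ has Hurewicz image $\rho\wedge1$. This proves~(i).

The fibre of $\Sph\to Z_\infty$ is the smash square of the fibre of
$\Sph\to\HF$. A class $g$ of filtration at least two thus maps to zero in
$\pi_0(Z\wedge W)$. It follows that $g\wedge\theta=0$, where $\theta$ is the
self-map of $M$ adjoint to $\Sph\to Z\to\End M$. But $\theta$ induces the
identity in homology, so it is an equivalence. This proves~(ii).
\end{proof}

\begin{prop}\label{prop:objects}
For every $d\geq0$ there is a non-zero finite spectrum $M$ such that
$N\otimes H_*M$ is the homology of a finite spectrum, for every finite
$\A_*$-comodule $N$ concentrated in degrees $0,\dots,d$.
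\end{prop}
\begin{proof}
Let $E$ be the $d$-skeleton of $\HF$, and let $F$ be the fibre of $DE\to\Sph$.
Filter $N$ by the subcomodules $N_{\leq j}$, and regard the quotient $N_j$ as a
trivial comodule in degree $j$. The comodule $\A_*\otimes N_j^\vee$ is
injective, so its unit map from $N_j^\vee$ extends over $(N_{\leq j})^\vee$. For
degree reasons, the extension lands in $H_*E\otimes N_j^\vee$. Dualising gives a
map $N_j\otimes H_*DE\to N_{\leq j}$ over $N_j$. Thus $N_{\leq j}$ is the pushout
of a diagram of comodules
\[
 N_j\otimes H_*DE\longleftarrow N_j\otimes H_*F
 \xrightarrow{\ \varphi\ }N_{\leq j-1}.
\]

We construct non-zero finite spectra $M_j$, independent of $N$, and finite
spectra $X_j$ with $H_*X_j\cong N_{\leq j}\otimes H_*M_j$. Start with
$M_{-1}=\Sph$ and $X_{-1}=0$. Let $S_j$ be a wedge of $j$-spheres with homology
$N_j$. The spectra $S_j\wedge F\wedge M_{j-1}$ and $X_{j-1}$ have homology in an
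interval of degrees that does not depend on $N$. By
Proposition~\ref{prop:maps}, there is a non-zero finite $M'$, also independent
of $N$, such that $\varphi\otimes\id$ is induced by a map
\[
 S_j\wedge F\wedge M_j\longrightarrow X_{j-1}\wedge M',
 \qquad\text{where }M_j=M_{j-1}\wedge M'.
\]
Let $X_j$ be its homotopy pushout along
$S_j\wedge F\wedge M_j\to S_j\wedge DE\wedge M_j$. The latter map is injective
in homology, so $H_*X_j$ is the pushout of the homologies, which is
$N_{\leq j}\otimes H_*M_j$. Finally, take $M=M_d$.
\end{proof}

\begin{ex}\leavevmode
\begin{enumerate}
\item Let $N$ have two basis elements joined by $\mathrm{Sq}^{2^i}$. For
 $i\geq4$ it is not the cohomology of a spectrum~\cite{Adams}. Nevertheless,
 $N\otimes H^*M$ is the cohomology of a finite spectrum for some non-zero
 finite~$M$.
\item Let $N$ be the finite subalgebra $\A(k)$, with any $\A$-module structure
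 extending its left regular action. Then some $N\otimes H^*M$ is realised. This
 gives finite spectra with $\A(k)$-free cohomology, as in~\cite{Mitchell}, in
 which the chosen $\A$-module structure occurs as a tensor factor.
\end{enumerate}
\end{ex}

\section{Adams spectral sequences}
\label{sec:ASS}

The preceding results determine what remains of the classical Adams spectral
sequence once smash factors are allowed. Here $\Ext$ is taken in the category of
$\A_*$-comodules.

\begin{prop}\label{prop:ext}
Let $N$ be an $\A_*$-comodule and let $c\in\Ext^{s,t}(\F,N)$, with $s\geq2$.
There is a non-zero finite spectrum $M$ such that $c$ maps to zero in
$\Ext^{s,t}(\F,N\otimes H_*\End M)$.
\end{prop}
\begin{proof}
Let $E$ be a skeleton of $\HF$ of dimension at least two, put
$\overline E=E/\Sph$, and let $f\in\Ext^1(H_*\overline E,\F)$ classify $H_*E$.
By the version of Lemma~\ref{lem:universal} for $\A_*$, it suffices to kill
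$f\otimes f$. Take $Z$, $\pi$, $M$ and $r$ as in the proof of
Proposition~\ref{prop:maps}, and put $R=\End M$.

The cofibre of $\pi$ is $\overline E\wedge E$. The pushout $Y$ of
$R\leftarrow Z\to E$ thus lies in a cofibre sequence
$R\to Y\to\overline E\wedge E$. This is short exact in homology, because $r_*$
vanishes on the kernel of $\pi_*$. The map $H_*E\to H_*Y$ shows that the
resulting class in $\Ext^1(H_*\overline E\otimes H_*E,H_*R)$ restricts to
$f\cdot1$ on $H_*\overline E\otimes1$. Hence $f\cdot1$ is killed by the
connecting map of
\[
 0\to H_*\overline E\to H_*\overline E\otimes H_*E\to
 H_*\overline E\otimes H_*\overline E\to0 .
\]
That connecting map is multiplication by $f$, so $(f\otimes f)\cdot1=0$.
\end{proof}

\begin{cor}\label{cor:ASS}
Let $W$ be a finite spectrum and let $c\in\Ext^{s,t}(\F,H_*W)$. There is a
non-zero finite spectrum $M$ such that, in the Adams spectral sequence of
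$W\wedge\End M$, the image of $c$ is a permanent cycle if $s\leq1$, and is zero
at $E_2$ if $s\geq2$.
\end{cor}
\begin{proof}
After suspending $W$, we may assume that $t=0$. The cases $s=0$ and $s\geq2$ are
Propositions~\ref{prop:H} and~\ref{prop:ext}. If $s=1$, write $c=\varphi_*f$ for
a skeleton $E$ of $\HF$ and a comodule map
$\varphi\co H_*D\overline E\to H_*W$. The class $f$ detects the boundary map of
$D\overline E\to DE\to\Sph$, so it is a permanent cycle. By
Proposition~\ref{prop:H}, $\varphi\otimes1$ is induced by a map
$D\overline E\to W\wedge\End M$ for some non-zero finite $M$, and the claim
follows by naturality.
\end{proof}

\begin{cor}\label{cor:unique}
If $X$ and $Y$ are finite spectra and $H^*X\cong H^*Y$ as $\A$-modules, then
$X\wedge M\simeq Y\wedge M$ for some non-zero finite spectrum $M$.
\end{cor}
\begin{proof}
By Theorem~\ref{thm:main}(i), there is a homology isomorphism
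$X\wedge M\to Y\wedge M$.
\end{proof}

\begin{cor}\label{cor:criterion}
Let $g\co X\to Y$ be a map of finite spectra with cofibre $Cg$. Then $g\wedge M$
is null for some non-zero finite $M$ if and only if $H_*g=0$ and the extension
\[
 0\to H_*Y\to H_*Cg\to\Sigma H_*X\to0
\]
splits after tensoring with the homology of some non-zero finite spectrum.
\end{cor}
\begin{proof}
Necessity follows from the K\"unneth theorem. Conversely, if the extension splits
after tensoring with $H_*M'$, then $g\wedge M'$ has Adams filtration at least
two, and Theorem~\ref{thm:main}(ii) applies.
\end{proof}

We do not know how small the spectrum $M$ of Theorem~\ref{thm:main} can be taken
as a function of $d$. The filtration bound in that theorem, on the other hand,
is optimal, by the following classical argument with the Cartan formula.

\begin{prop}
No non-zero finite spectrum annihilates any of the maps $2$, $\eta$, $\nu$,
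$\sigma$.
\end{prop}
\begin{proof}
Let $g$ be one of these maps. Then $H^*Cg$ has a basis $x,\mathrm{Sq}^kx$, with
$k\in\{1,2,4,8\}$. Given a non-zero finite $M$, let $t\geq0$ be maximal such
that $\mathrm{Sq}^t$ is non-zero on $H^*M$, and choose $y$ with
$\mathrm{Sq}^ty\neq0$. Then
\[
 \mathrm{Sq}^{t+k}(x\otimes y)=\mathrm{Sq}^kx\otimes\mathrm{Sq}^ty\neq0 .
\]
If $g\wedge M$ were null, then $Cg\wedge M$ would be equivalent to
$M\vee\Sigma^kM$, on whose cohomology $\mathrm{Sq}^{t+k}$ vanishes.
\end{proof}

\end{document}
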